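\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,enumerate}

\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\DeclareMathOperator{\op}{op}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\K{\mathbb K}
\def\M{\mathcal M}
\def\eps{\varepsilon}

\begin{document}
\title[Undecidability of elliptic boundary problems]{Undecidability of elliptic
boundary problems on manifolds with geometric corners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Shapiro--Lopatinsky condition has no effective counterpart at
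geometric corners. We construct a two-parameter family of second order elliptic
systems with constant coefficients whose Dirichlet problem is Fredholm in every
smooth bounded domain in $\R^4$. For rational parameters, no algorithm decides
whether it is Fredholm in a cube, and no algorithm that always terminates
computes the index of the Fredholm members. Unique solvability is undecidable
in cubes of every dimension $n\ge4$. For strongly elliptic systems arbitrarily
close to the Laplacian, it is undecidable whether the leading singular exponent
at a vertex lies below a fixed rational number. The proofs realize a
two-counter machine exactly in the algebra generated by the operators
$\Delta^{-1}\partial_j\partial_k$.
\end{abstract}

\subjclass[2020]{Primary: 35J57; Secondary: 58J32, 47A53, 03D35}
\keywords{Boundary value problems, manifolds with corners, Fredholm index,
singular exponents, undecidability}

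\maketitle

\section{Introduction}\label{sec-intro}

\noindent
We study the Fredholm property, the index, and the singularities of solutions
of elliptic boundary value problems near points where several boundary faces
meet. The question is whether these can be determined from the coefficients by
a finite procedure. We show that from dimension four on they cannot, even for
the Dirichlet problem for a system with constant coefficients in a cube.

When the boundary is smooth and compact, the answer is classical. A problem is
Fredholm precisely when its principal symbol is invertible and the
Shapiro--Lopatinsky condition holds \cite{ADN}. Both conditions belong to
finite-dimensional linear algebra with parameters. For constant rational
coefficients they can therefore be decided by Tarski's elimination
\cite{Tarski}; see \cite{KT} for practical tests. The index is a topological
invariant of the same symbols \cite{AB,BdM}.

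Elliptic theory on singular and noncompact spaces follows this pattern. Each
stratum contributes a model problem, and the Fredholm property is derived from
the invertibility of all model problems. This is due to Kondratyev \cite{Kon}
for conical points, and to Maz'ya and Plamenevskii \cite{MP} and Dauge
\cite{Dauge} for edges and polyhedral vertices. Schulze's symbol hierarchies
\cite{Schulze} extend the scheme to corners of higher order. Krainer
\cite{Krainer} carried it out for manifolds with polycylindrical ends. He
assumes that the faces carrying boundary conditions are pairwise disjoint. The
case where they meet is that of geometric corners, and he poses its general
understanding as an open problem. In contrast to the smooth case, the model
problem at a corner is again a partial differential equation. Its invertibility
has been settled for many particular operators \cite{KMR}, but no general test
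is known.

We prove that there is no such test. The results concern fixed families
$A_0+qA_1+yA_2$ of second order systems with constant coefficients, so the
input of the decision problem consists of just two numbers.
\begin{itemize}
\item It is undecidable whether the Dirichlet problem in the four-dimensional
cube is Fredholm, although all model problems except those at the vertices are
invertible. Moreover, no index formula can be evaluated by an algorithm that
terminates for all rational $q,y$ (Theorem \ref{thm-main} and Corollary
\ref{cor-undec}).
\item For formally self-adjoint systems, unique solvability is undecidable in
cubes of every dimension $n\ge4$, and in products of the four-dimensional cube
with $\R^k$. The norm of the solution operator has no computable bound
(Corollary \ref{cor-higher}).
\item For strongly elliptic systems arbitrarily close to the Laplacian, it is
undecidable whether the leading singular exponent at a vertex is smaller than
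a certain fixed rational number (Theorem \ref{thm-exponent}).
\end{itemize}
Thus Krainer's problem has a negative answer if one asks for criteria that can
be checked, as in the smooth case. This does not conflict with the criteria
quoted above, or with the numerical approximation of exponents. It shows that
the vertex condition in those criteria cannot be replaced by a decidable one.
Our systems are large, and we leave dimensions two and three open.

Undecidability is known in several neighbouring subjects. Closest in spirit are
Gamarnik's encoding of counter machines in random walks in an orthant
\cite{Gamarnik} and Grabowski's encoding of machines in group rings
\cite{Grabowski}. See also \cite{FNT} on operator norms, \cite{CPW} on spectral
gaps of lattice systems, and \cite{DL} on formal solutions of differential
equations. In noncomputability results for boundary problems such as
\cite{BPP}, the data are general computable functions. We know of no earlier
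result of this kind for the Fredholm property of elliptic problems with
constant coefficients.

On a lattice, coordinates serve as counters. For an elliptic operator this does
not work, because an operation on one variable that leaves the others untouched
is not pseudolocal. We store the counters as angular momenta in two orthogonal
planes of frequency space. A counter is tested by a trace on an edge of
codimension two. Every operation disturbs the radial variables, but this only
produces explicit Beta factors. We also use Minsky's simulation of machines
\cite{Minsky}, Higman's linearization \cite{Higman}, a Capelli polynomial
\cite{Rowen}, and an interpolation series of the kind introduced by St\"ackel
\cite{Stackel}.

Section \ref{sec-results} states the theorems and derives them from the
constructions of Section \ref{sec-algebra}. The latter section does not depend
on the former, apart from notation.

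\section{Geometric corners and elliptic boundary value problems}\label{sec-results}

\subsection{Systems and their model problems}

By a \emph{system} we mean an operator
$$
A=A(\partial)=\sum_{1\le j\le k\le4}A_{jk}\,\partial_j\partial_k
$$
with constant real $N\times N$ matrices $A_{jk}$. Let $Q=(0,\pi)^4$ and
$\Gamma=(0,\infty)^4$. By homogeneity the side length of $Q$ is immaterial. The
Dirichlet problem in the cube is the bounded operator
\begin{equation}\label{dirichlet}
A:H^1_0(Q)^N\to H^{-1}(Q)^N .
\end{equation}
If $\Omega\subset\R^4$ is a product of lines and half-lines, we write
$\dot H^1_0(\Omega)$ for the completion of $C_0^\infty(\Omega)$ in the norm
$\|\nabla u\|$, and $\dot H^{-1}(\Omega)$ for its dual. Function spaces are
complex, and unmarked norms of functions are $L^2$-norms.

\begin{definition}\label{def-away}
A system $A$ is \emph{elliptic away from the vertices} if the following hold.
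\begin{enumerate}[i)]
\item $A(\xi)$ is invertible for $0\ne\xi\in\R^4$.
\item $A(\nu\partial_t+i\zeta):H^1_0(\R_+)^N\to H^{-1}(\R_+)^N$ is invertible
for every unit vector $\nu\in\R^4$ and every real $\zeta\perp\nu$, $\zeta\ne0$.
\item $A:\dot H^1_0(\Omega)^N\to\dot H^{-1}(\Omega)^N$ is invertible whenever
$\Omega$ is a product of lines and half-lines with at least one factor $\R$.
\end{enumerate}
\end{definition}

Conditions i) and ii) are ellipticity and the Shapiro--Lopatinsky condition for
all half-spaces. They make the Dirichlet problem Fredholm in every smooth
bounded domain. The sets in iii) are the tangent cones to $Q$ at all points
other than the sixteen vertices.

Fix an effective list $\M_1,\M_2,\dots$ of Turing machines, each started on the
empty tape. A machine accepts, rejects, or never halts. No algorithm decides
from $l$ whether $\M_l$ halts. Also, no decidable set contains the indices of
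all accepting machines and of no rejecting one.

\subsection{The Dirichlet problem in the cube}

\begin{theorem}\label{thm-main}
There exist systems $A_0,A_1,A_2$ with integer coefficients, a real analytic
function $\Phi:[0,1]\to\R$, and a computable sequence of rational numbers $y_l$
with the following properties. Put $A(q,y)=A_0+qA_1+yA_2$ for $q\in[0,1]$ and
$y\in\R$.
\begin{enumerate}[a)]
\item Every $A(q,y)$ is elliptic away from the vertices.
\item The Dirichlet problem \eqref{dirichlet} for $A(q,y)$ is Fredholm of index
$0$ if $y<\Phi(q)$, and Fredholm of index $16$ if $y>\Phi(q)$. It is not
semi-Fredholm if $y=\Phi(q)$.
\item We have $y_l<\Phi(1/l)$ if $\M_l$ accepts, $y_l>\Phi(1/l)$ if $\M_l$
rejects, and $y_l=\Phi(1/l)$ if $\M_l$ never halts.
\end{enumerate}
\end{theorem}

\begin{proof}
We use the notation of Section \ref{sec-algebra}. Take the operator $M$ of
Proposition \ref{prop-M}, with $\varsigma=-1$ and the strip $2\le\re z\le3$.
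Take the polynomial $H$ of Lemma \ref{lem-H}, with its symbol $h$. The number
$\kappa=1/h(5/2)$ is rational. Put
$$
F=1+H\bigl(M+5(u_2-u_1)-y-\kappa\bigr).
$$
By \eqref{schur} and Lemma \ref{lem-linear} there is a family $A(q,y)$ with
rational coefficients such that $\Delta^{-1}A(q,y)$ and $F\oplus1$ differ by
invertible factors in each of the realizations (R1)--(R3). We multiply the
family by a common denominator.

In the realizations that occur in Definition \ref{def-away} we have $H=0$ by
Lemma \ref{lem-H}, hence $F=1$. This proves a).

Write $z=(5+is)/2$. By \eqref{moments} we have
$5\langle u_2-u_1\rangle=5-2z=-is$. On the orthant, $F$ therefore has the
symbol
$$
f=1+h(z)\bigl(m(z;q)-is-y-\kappa\bigr),
$$
which tends to $1$ as $s\to\pm\infty$. Define $\Phi(q)=m(5/2;q)$. This function
is real analytic, since the series for $m$ converges uniformly for complex
$|q|\le2$.

As a function of $s$, $m$ is holomorphic and bounded by $1/4$ for
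$|\im s|\le1$, and it is real at $s=0$. Cauchy's estimate gives
$|\im m|\le|s|/4$ for real $s$. Since $h>0$, the imaginary part of $f$ has the
sign of $-s$ for $s\ne0$. At $s=0$ we have
$$
f=h(5/2)\bigl(\Phi(q)-y\bigr).
$$
So $f$ has a real zero exactly when $y=\Phi(q)$. Its winding number is $0$ if
$y<\Phi(q)$, and $1$ if $y>\Phi(q)$. Proposition \ref{prop-cube} now gives b).

Finally put $y_l=m_l(5/2)$, with the finite sum $m_l$ of \eqref{interp}. By
\eqref{beta} the numbers $c_j(5/2)$ are positive and rational, so $(y_l)$ is a
computable sequence in $\Q$. By \eqref{interp}, $\Phi(1/l)-y_l$ vanishes if
$\M_l$ never halts, and otherwise has the sign of $\omega_l(1/l)$. This
proves c).
\end{proof}

\begin{corollary}\label{cor-undec}
Consider the problem \eqref{dirichlet} for $A(q,y)$, with rational $q\in[0,1]$
and rational $y$.
\begin{enumerate}[a)]
\item No algorithm decides whether it is Fredholm.
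\item No algorithm that terminates for all such $q,y$ returns the index
whenever the problem is Fredholm.
\item If ZFC is consistent, there are $q,y$ for which the problem is not
Fredholm, while this fact has no proof in ZFC.
\end{enumerate}
\end{corollary}

\begin{proof}
Applied to $(1/l,y_l)$, an algorithm as in a) would decide halting. One as in
b) would separate the accepting from the rejecting machines. For c), let $\M_l$
search for a contradiction in ZFC and apply G\"odel's second incompleteness
theorem.
\end{proof}

We pass to higher dimensions. Let $k\ge0$, and let $\Omega''\subset\R^k$ be
open and nonempty. Derivatives in the new variables are marked by two primes.
For $A=A(q,y)$, with formal adjoint $A^T$, put
$$
\tilde A=\begin{pmatrix}1-\Delta''&A\\A^T&\Delta''-1\end{pmatrix}.
$$

\begin{corollary}\label{cor-higher}
The operator $\tilde A$ is formally self-adjoint and elliptic, and its
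Dirichlet problem satisfies the Shapiro--Lopatinsky condition in every
half-space of $\R^{4+k}$. The map
$$
\tilde A:H^1_0(Q\times\Omega'')^{2N}\to H^{-1}(Q\times\Omega'')^{2N}
$$
is invertible if $y\ne\Phi(q)$, and is not semi-Fredholm if $y=\Phi(q)$. In
particular, its invertibility is undecidable for rational $q,y$. For $k=0$, no
computable function of the rational pair $(q,y)$ bounds $\|\tilde A^{-1}\|$
whenever the inverse exists.
\end{corollary}

For $\Omega''=\R^k$ this is a manifold with polycylindrical ends whose regular
boundary faces meet, which is the situation excluded in \cite{Krainer}.

\begin{proof}
If $U=(u,v)$ has zero boundary values, the terms with $A$ and $A^T$ cancel in
\begin{equation}\label{energy}
\re\bigl(\tilde AU,(u,-v)\bigr)=\|\nabla''U\|^2+\|U\|^2 .
\end{equation}
The same cancellation shows that a null vector of the principal symbol, or of
one of the half-line problems, is annihilated by $\nabla''$. A nonzero null
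vector thus forces $\xi''=0$, respectively $\nu''=\zeta''=0$. These cases are
excluded by i) and ii) of Definition \ref{def-away} for $A$ and $A^T$. The
half-line problems are self-adjoint and Fredholm, so they are invertible.

Let $y\ne\Phi(q)$. Then
$\|\nabla u\|\le C(\|Au\|_{H^{-1}}+\|u\|)$ on $H^1_0(Q)^N$. We claim that,
uniformly for $\varrho\ge1$,
\begin{equation}\label{param}
Au=\Div g+\varrho g_0\quad\Longrightarrow\quad
\|\nabla u\|\le C\bigl(\|g\|+\|g_0\|+\varrho\|u\|\bigr).
\end{equation}
Take a partition of unity at scale $1/\varrho$ with bounded overlap. For each
member $\chi$ we have $A(\chi u)=\Div g'+\varrho g_0'$, where $g'$ and $g_0'$
are supported in the support of $\chi$ and are bounded pointwise by
$C(|g|+|g_0|+\varrho|u|)$. H\"older's inequality and $H^1_0(Q)\subset L^4(Q)$
give $\|\varrho g_0'\|_{H^{-1}}\le C\|g_0'\|$. Applying the previous estimate
to each $\chi u$ and summing the squares yields \eqref{param}. The same holds
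for $A^T$.

Let $\tilde A_\varrho$ be the operator on $Q$ obtained by replacing
$1-\Delta''$ with $\varrho^2$. Put
$\|U\|_\varrho^2=\|\nabla U\|^2+\varrho^2\|U\|^2$, and let
$\|\cdot\|'_\varrho$ be the dual norm. From \eqref{param} and the analogue of
\eqref{energy} we get
$$
\|U\|_\varrho\le C\bigl(\|\tilde A_\varrho U\|'_\varrho+\varrho\|U\|\bigr),
\qquad
\varrho^2\|U\|^2\le\|\tilde A_\varrho U\|'_\varrho\,\|U\|_\varrho .
$$
Hence $\|U\|_\varrho\le C\|\tilde A_\varrho U\|'_\varrho$. By the spectral
theorem for the Dirichlet realization of $1-\Delta''$, the operator $\tilde A$
is bounded below. Being self-adjoint, it is invertible.

If $y=\Phi(q)$, there are $v_n\rightharpoonup0$ in $H^1_0(Q)^N$ with
$\|\nabla v_n\|=1$ and $Av_n\to0$. For $0\ne\varphi\in C_0^\infty(\Omega'')$,
the functions $(0,v_n\varphi)$ form a singular sequence for $\tilde A$.

Finally let $k=0$, and suppose that $C(q,y)$ is a computable bound. Then $\M_l$
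never halts if and only if, at $(1/l,y_l)$, some finite sine sum $U$ with
coefficients in $\Q(i)$ satisfies $\|U\|_{H^1}>C\|\tilde AU\|_{H^{-1}}$. Both
norms can be computed to any accuracy, since the frequencies above $L$
contribute at most $\|\tilde AU\|/L$ to the second one. Searching for $U$ while
running $\M_l$ would decide halting.
\end{proof}

\subsection{Singular exponents of strongly elliptic systems}

For a strongly elliptic system, \eqref{dirichlet} is always invertible, and the
main question is the behaviour of solutions at the vertices. Let
$\Sigma=\Gamma\cap S^3$. A number $\lambda\in\C$ is a \emph{singular exponent}
of $A$ if
$$
A\bigl(|x|^\lambda U(x/|x|)\bigr)=0\ \text{ in }\Gamma
\quad\text{for some }0\ne U\in H^1_0(\Sigma)^N .
$$
Such a solution has finite energy near the vertex when $\re\lambda>-1$. Let
$\lambda_1(A)$ be the infimum of the real parts of these exponents. It governs
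the rate at which solutions vanish at the vertex \cite{Dauge,KMR}. For the
Laplacian $\lambda_1=4$, with the solution $x_1x_2x_3x_4$.

\begin{theorem}\label{thm-exponent}
There is an $N$ with the following property. For every $\eta>0$ there exist a
rational number $\lambda_0\in(3,4)$, a real number field $\K$, systems
$A_0,A_1,A_2$ of size $N$ with coefficients in $\K$, and a computable sequence
$y_l\in\K\cap[0,1]$ such that:
\begin{enumerate}[a)]
\item All coefficients of $A_0-\Delta$, $A_1$ and $A_2$ have modulus less than
$\eta$.
\item The number $\lambda_1(A_0+l^{-1}A_1+y_lA_2)$ is smaller than $\lambda_0$
if $\M_l$ halts, and equals $\lambda_0$ if $\M_l$ never halts.
\end{enumerate}
\end{theorem}

\begin{proof}
Define $\mathfrak D_{jk}(\lambda):H^1_0(\Sigma)\to H^{-1}(\Sigma)$ by
$\partial_j\partial_k(|x|^\lambda U)=|x|^{\lambda-2}\mathfrak D_{jk}(\lambda)U$.
Then $\mathfrak D=\sum_j\mathfrak D_{jj}=\Delta_\Sigma+\lambda(\lambda+2)$. The
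first Dirichlet eigenvalue of $\Sigma$ is $24$. So $-\mathfrak D(\lambda)$ is
coercive for the norm $(\|\nabla U\|^2+(1+|\lambda|^2)\|U\|^2)^{1/2}$, uniformly
on closed substrips of $-6<\re\lambda<4$. The operators
$$
X_{jk}(\lambda)=\mathfrak D(\lambda)^{-1}\mathfrak D_{jk}(\lambda)
$$
are therefore holomorphic in this strip, and uniformly bounded in these norms
on closed substrips. They form a further realization in the sense of Section
\ref{subsec-linear}. We use the variable $z=(4-\lambda)/2$.

Let $n$ be large. Put $z_0=1/n$, $\lambda_0=4-2/n$, $\K=\Q(\sin\pi z_0)$ and
$\delta=b(z_0)^{-4}$. By \eqref{beta}, $\delta\in\K$, and $\delta\to0$ as
$n\to\infty$. Take $M$ from Proposition \ref{prop-M}, with $\varsigma=1$ and
the strip $z_0/2\le\re z\le3$. Choose $\eps<1/n$ so small that the Neumann
series for $R^{-1}$ also converges in the new realization throughout this
strip. Put
$$
F=1-Y,\qquad Y=\delta K(y+M).
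$$
Apply Lemma \ref{lem-linear} to the matrix \eqref{schur}. As $n\to\infty$ that
matrix tends to the identity, while its size and its monomials stay the same.
This gives a family satisfying a), with $N$ independent of $n$. In the strip,
$\lambda$ is a singular exponent of $A_0+qA_1+yA_2$ exactly when $1-Y(\lambda)$
has a nontrivial kernel.

On the orthant, the range of $Y$ lies in that of $W$, and $Y$ has the symbol
$$
g(z)=\delta\,b(z)^4\bigl(y+m(z;q)\bigr).
$$
Consequently $Y^2$ equals $Y$ multiplied by the function $g$ of the generator
of dilations. The Mellin transform in $|x|$ decomposes $\dot H^1_0(\Gamma)$
over the line $\re\lambda=-1$, and $X_{jk}$ acts on the fibres as
$X_{jk}(\lambda)$. The dilation $u\mapsto tu(t\,\cdot)$ acts on a fibre by
$t^{\lambda+1}$, and on $W(r^{is})$ by $t^{-is}$. So the two uses of the letter
$z$ agree, and
\begin{equation}\label{square}
Y(\lambda)^2=g(z)\,Y(\lambda)
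\end{equation}
on that line. By analytic continuation \eqref{square} holds in the open strip.

If $g(z)\ne1$, then $1+Y/(1-g)$ inverts $1-Y$. If $g(z)=1$, then $(1-Y)Y=0$.
Moreover $Y(\lambda)\ne0$ in this case. Indeed, $Y$ is not identically zero, so
at a zero of $Y$ a comparison of vanishing orders in \eqref{square} would give
$g(z)=0$. Thus the singular exponents in the strip are the solutions of
$g(z)=1$.

Now let $q=1/l$ and $y=y_l:=1-m_l(z_0)$. All $\omega_j(q)$ are nonnegative
because $\varsigma=1$. Hence $y_l\in\K\cap[3/4,1]$, and this sequence is
computable. The function $g$ is a sum of products of Beta functions with
nonnegative coefficients. It is therefore convex for real $z$, and
$|g(z)|\le g(\re z)$. Also $g(5/2)<1$. By \eqref{interp}, $g(z_0)>1$ if $\M_l$
halts, and $g(z_0)=1$ otherwise.

In the first case $g=1$ at some point of $(z_0,5/2)$, which gives an exponent
in $(-1,\lambda_0)$. In the second case $\lambda_0$ is an exponent, and $|g|<1$
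for $z_0<\re z\le5/2$. This proves b).
\end{proof}

\section{Counter machines in the algebra of the Dirichlet Laplacian}\label{sec-algebra}

This section provides the operators used above. There are four tasks.
\begin{itemize}
\item Section \ref{subsec-linear} converts rational expressions in the
operators $\Delta^{-1}\partial_j\partial_k$ into systems.
\item Sections \ref{subsec-traces} and \ref{subsec-symbols} find trace
operators among these expressions and compute their action at a vertex.
\item Section \ref{subsec-programs} assembles them into a machine.
\item Section \ref{subsec-cube} transfers the result from the orthant to the
cube.
\end{itemize}

\subsection{Realizations and linearization}\label{subsec-linear}

Consider polynomials in ten noncommuting letters $x_{jk}$, $1\le j\le k\le4$. A
\emph{realization} replaces $x_{jk}$ by
$X_{jk}=\Delta^{-1}\partial_j\partial_k$, acting in one of the following
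spaces.
\begin{enumerate}[(R1)]
\item $H^1_0(Q)$, or $\dot H^1_0(\Omega)$ for a product $\Omega$ of lines and
half-lines.
\item $\C$, with $\partial=i\xi$ and $\xi\ne0$.
\item $H^1_0(\R_+)$, with $\partial=\nu\partial_t+i\zeta$ as in Definition
\ref{def-away}.
\end{enumerate}
We use the inner product $\sum_j(\partial_ju,\partial_jv)$. Then $X_{jk}$ is
the operator of the form $(\partial_ju,\partial_kv)$. It is a self-adjoint
contraction, and $\sum_jX_{jj}=1$. A polynomial and its realizations are
denoted by the same symbol.

\begin{lemma}\label{lem-linear}
Let $p=\bigl(\begin{smallmatrix}p_{11}&p_{12}\\p_{21}&p_{22}\end{smallmatrix}\bigr)$
be a square matrix of polynomials in the $x_{jk}$ and in two parameters $q,y$,
with coefficients in a field $\K\subset\R$. There is a family of systems
$A=A_0+qA_1+yA_2$ over $\K$ with the following property. In every realization
in which $p_{22}$ is invertible,
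$$
\Delta^{-1}A=U\bigl((p_{11}-p_{12}p_{22}^{-1}p_{21})\oplus1\bigr)V
$$
with invertible operators $U,V$. If $p\to1$ coefficientwise, with its size and
its set of monomials fixed, then we can arrange that $A_0\to\Delta$ and
$A_1,A_2\to0$, with $N$ fixed.
\end{lemma}

\begin{proof}
Treat $q$ and $y$ as further letters. Suppose that an entry of $p$ contains a
term $txw$, where $t\in\K$, $x$ is a letter, and $w$ is a nonempty word. Choose
a rational $t'$ within a factor $2$ of $|t|^{1/2}$. Write
$p=p'+\mathbf b\mathbf c$, where the column $\mathbf b$ has the single nonzero
entry $t'x$ and the row $\mathbf c$ has the single nonzero entry $(t/t')w$.
Higman's identity \cite{Higman} reads
$$
\begin{pmatrix}1&\mathbf b\\0&1\end{pmatrix}
\begin{pmatrix}p&0\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\-\mathbf c&1\end{pmatrix}
=\begin{pmatrix}p'&\mathbf b\\-\mathbf c&1\end{pmatrix}.
$$
After finitely many such steps we reach a matrix
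$\ell_0+\sum\ell_{jk}x_{jk}+q\ell'+y\ell''$ with constant $\ell$'s. Put
$$
A_0=\ell_0\Delta+\sum\ell_{jk}\partial_j\partial_k,\qquad
A_1=\ell'\Delta,\qquad A_2=\ell''\Delta .
$$
Block elimination in $p$ gives the stated formula. The last assertion holds
because the number of steps is fixed, and each step creates two coefficients of
order $|t|^{1/2}$.
\end{proof}

\subsection{Traces on the edges}\label{subsec-traces}

Put $a_j=x_{jj}$ and
$$
u_1=a_1+a_2,\qquad u_2=a_3+a_4,\qquad d_1=a_1-a_2,\qquad d_2=a_3-a_4 .
$$
Let $\delta_j(p)=a_jpu_2-u_2pa_j$ for $j=1,2$, and
$\delta_j(p)=a_jpu_1-u_1pa_j$ for $j=3,4$. Define
$$
T_1=-\delta_1\delta_2(x_{12}),\qquad T_2=-\delta_3\delta_4(x_{34}),\qquad
K=(T_2T_1)^2 .
$$

We identify $H^1_0(Q)$ with $\ell^2(\N^4)$, where $\N=\{1,2,\dots\}$, by means
of the orthonormal basis $(2/\pi)^2|\xi|^{-1}\prod_j\sin\xi_jx_j$. Likewise we
identify $\dot H^1_0(\Gamma)$ with $L^2(\Gamma)$ by $u\mapsto|\xi|\hat u$,
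where $\hat u$ is the unitary sine transform. In both cases $a_j$ becomes
multiplication by $\xi_j^2/|\xi|^2$. Introduce coordinates $r_j>0$ and
$\theta_j\in(0,\pi)$ by
$$
\xi_1+i\xi_2=r_1e^{i\theta_1/2},\qquad \xi_3+i\xi_4=r_2e^{i\theta_2/2}.
$$
Then $u_j=r_j^2/|\xi|^2$ and $d_j=u_j\cos\theta_j$. Put
$$
v_1=\xi_1\xi_2\,r_2^2\,|\xi|^{-5},\qquad v_2=\xi_3\xi_4\,r_1^2\,|\xi|^{-5}.
$$

\begin{lemma}\label{lem-traces}
Write $\eta=(\eta_1,\eta_2,\xi_3,\xi_4)$.
\begin{enumerate}[a)]
\item On the cube,
$(T_1\phi)(\xi)=\frac{16}{\pi^2}v_1(\xi)\sum v_1(\eta)\phi(\eta)$. The sum runs
over $\eta_1,\eta_2\in\N$ with $\xi_1+\eta_1$ and $\xi_2+\eta_2$ both odd.
\item On the orthant,
$(T_1\phi)(\xi)=\frac4{\pi^2}v_1(\xi)\int v_1(\eta)\phi(\eta)\,d\eta_1d\eta_2$.
\item On a product $\Omega$ whose first or second factor is $\R$, we have
$T_1=0$.
\end{enumerate}
The same statements hold for $T_2$ with the two planes interchanged.
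\end{lemma}

\begin{proof}
For functions of one variable let $\mathfrak d(\phi,\psi)=(\phi',\psi)$. If
$\phi$ and $\psi$ are smooth and vanish at the endpoints of $(0,\pi)$,
integration by parts gives
$$
\mathfrak b(\phi,\psi):=\mathfrak d(\phi,-\psi'')-\mathfrak d(-\phi'',\psi)
=\phi'(0)\overline{\psi'(0)}-\phi'(\pi)\overline{\psi'(\pi)} .
$$
On the half-line the last term is absent. In the sine basis of $(0,\pi)$, the
matrix of $\mathfrak b$ is $\frac2\pi\xi\eta\bigl(1-(-1)^{\xi+\eta}\bigr)$. On
the half-line its kernel is $\frac2\pi\xi\eta$.

Let $\phi,\psi$ be finitely supported on $\N^4$, or belong to
$C_0^\infty(\Gamma)$. Then $(X_{12}\phi,\psi)$ is the form
$-\mathfrak d\otimes\mathfrak d\otimes1$ evaluated on the functions with sine
transforms $\phi/|\xi|$ and $\psi/|\xi|$. This form is diagonal in
$(\xi_3,\xi_4)$. Applying $\delta_j$, $j=1,2$, therefore has three effects. It
replaces the $j$-th factor $\mathfrak d$ by $\mathfrak b$, it multiplies the
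form by $r_2^2$, and it divides both arguments by $|\xi|^2$. This gives a)
and b).

For c), suppose that the first factor is $\R$. Take the Fourier transform in
$x_1$, and the Fourier or sine transforms in $x_3$ and $x_4$. All letters
occurring in $T_1$ then act fibrewise. In each fibre $a_1=\xi_1^2G$ and
$u_2=r_2^2G$, where $G=(\xi_1^2+r_2^2-\partial_2^2)^{-1}$. So $\delta_1$
annihilates every fibrewise operator. If the second factor is $\R$, the same
argument gives $\delta_2(X_{12})=0$.
\end{proof}

\subsection{Symbols at the vertex}\label{subsec-symbols}

Here we work on the orthant. Let $\mathsf p$ be the orthogonal projection of
$L^2(0,\pi)$ onto the span of $\sin\theta$. In polar coordinates, Lemma
\ref{lem-traces} b) says that
\begin{equation}\label{polar}
\begin{gathered}
T_1\bigl(\phi(r_1,r_2)\psi_1(\theta_1)\psi_2(\theta_2)\bigr)
=(t_1\phi)\,(\mathsf p\psi_1)\,\psi_2,\\
t_1\phi=\frac{r_1^2r_2^4}{4\pi|\xi|^5}\int_0^\infty
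\frac{\phi(r,r_2)\,r^3\,dr}{(r^2+r_2^2)^{5/2}} .
\end{gathered}
\end{equation}
There is a symmetric formula for $T_2$, with a radial operator $t_2$. Define
$$
W:L^2(\R_+,dr/r)\to L^2(\Gamma),\qquad Wg=w(\xi)g(r_1),\qquad
w=c\,\frac{r_1r_2^2}{|\xi|^5}\sin\theta_1\sin\theta_2 ,
$$
where $c>0$ makes $W$ an isometry. By \eqref{polar}, the range of $T_2T_1$, and
hence that of $K$, lies in the range of $W$.

Let $z=(5+is)/2$. For a bounded function $g$ on the line $\re z=5/2$, let
$\op(g)$ be the Mellin multiplier that multiplies $r^{is}$ by $g(z)$. We say
that an operator $Y$ \emph{has the symbol} $g$ if $YW=W\op(g)$. Symbols add and
multiply.

For integers $\mu,\mu'\ge0$ and $0<\re z<5$ put
$b_{\mu\mu'}(z)=\frac1{8\pi}\mathrm B(z+\mu,5-z+\mu')$ and $b=b_{00}$. The
functional equations of the Gamma function give
\begin{equation}\label{beta}
b_{\mu\mu'}(z)=\frac{(z)_\mu(5-z)_{\mu'}}{(5)_{\mu+\mu'}}\,b(z),\qquad
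b(z)=\frac{(1-z)(2-z)(3-z)(4-z)}{192\sin\pi z},
\end{equation}
where $(z)_\mu$ is the rising factorial. The Beta integral shows that
$b_{\mu\mu'}$ is positive and logarithmically convex on $(0,5)$, and that
$|b_{\mu\mu'}(z)|\le b_{\mu\mu'}(\re z)\le b(\re z)$. On the line $\re z=5/2$
the function $b$ is a positive multiple of $|\Gamma(z)|^2$, so it is positive
and decays exponentially.

Let $\phi_1=r_1^{1+is}r_2^2|\xi|^{-5}$ and $\phi_2=r_1^2r_2^{1+is}|\xi|^{-5}$.
Up to a constant, $\phi_1$ is the radial part of $W(r^{is})$. The integral in
\eqref{polar} gives
\begin{equation}\label{radial}
t_1\bigl(u_1^\mu u_2^{\mu'}\phi_1\bigr)=b_{\mu\mu'}(z)\,\phi_2,\qquad
t_2\bigl(u_2^\mu u_1^{\mu'}\phi_2\bigr)=b_{\mu\mu'}(z)\,\phi_1 .
\end{equation}
All these integrals converge absolutely. By Mellin inversion and Fubini's
theorem, symbols of words in which $T_1$ and $T_2$ alternate can therefore be
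computed by applying them to $W(r^{is})$.

In particular, let $p$ be a polynomial in $u_1,u_2,d_1,d_2$. Then $Kp$ has the
symbol $b^4\langle p\rangle$, where the linear functional $\langle\cdot\rangle$
is given by
\begin{equation}\label{moments}
\bigl\langle u_1^\mu u_2^{\mu'}\cos^n\theta_1\cos^{n'}\theta_2\bigr\rangle
=\frac{(z)_\mu(5-z)_{\mu'}}{(5)_{\mu+\mu'}}\,\mathsf m_n\mathsf m_{n'} .
\end{equation}
Here $\mathsf m_n=\frac2\pi\int_0^\pi\cos^n\theta\sin^2\theta\,d\theta$, so
that $\mathsf m_0=1$, $\mathsf m_1=0$ and $\mathsf m_2=1/4$.

The next polynomial vanishes on all half-spaces, including those not parallel
to a face of $Q$.

\begin{lemma}\label{lem-H}
Let $(\gamma_1,\gamma_2,\gamma_3,\gamma_4)=(1,u_1,d_1,d_2)$ and
$$
H=\sum_{\sigma\in S_4}\sgn(\sigma)\,
K\gamma_1\gamma_{\sigma(1)}\,K\gamma_2\gamma_{\sigma(2)}\,
K\gamma_3\gamma_{\sigma(3)}\,K\gamma_4\gamma_{\sigma(4)}\,K .
$$
Then $H=0$ in \textup{(R2)}, in \textup{(R3)}, and on every product $\Omega$
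with a factor $\R$. On the orthant, $Hp$ has the symbol $h\langle p\rangle$ for
$p$ as above, where
$$
h(z)=b(z)^{20}\,\frac{z^2(5-z)^2(z+1)(6-z)}{150\cdot120^2}.
$$
On the line $\re z=5/2$ the function $h$ is positive and decays exponentially,
and $h(5/2)$ is rational.
\end{lemma}

\begin{proof}
The sum is multilinear and alternating in the four factors
$\gamma_{\sigma(j)}$. It therefore vanishes whenever
$\gamma_1,\dots,\gamma_4$ are linearly dependent. This is clear in (R2). In
(R3), the identity and all $X_{jk}$ lie in the span of the three operators
$\Delta^{-1}$, $\Delta^{-1}\partial_t$ and $\Delta^{-1}\partial_t^2$. On a
product with a factor $\R$ we have $K=0$ by Lemma \ref{lem-traces} c).

On the orthant, $Hp$ has the symbol
$b^{20}\det\bigl(\langle\gamma_j\gamma_k\rangle\bigr)\langle p\rangle$. By
\eqref{moments} this matrix is block diagonal. The determinant is the product
of
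$$
\langle u_1^2\rangle-\langle u_1\rangle^2=\frac{z(5-z)}{150},\qquad
\langle d_1^2\rangle=\frac{z(z+1)}{120},\qquad
\langle d_2^2\rangle=\frac{(5-z)(6-z)}{120}.
$$
On the line we have $5-z=\bar z$, and $b(5/2)=3/1024$.
\end{proof}

\subsection{Counter programs}\label{subsec-programs}

A \emph{program} is a finite directed graph with a start vertex and an end
vertex. It acts on two counters with values in $\Z$. Every edge carries one of
the following labels:
\begin{itemize}
\item $I_j$ or $D_j$, which raises or lowers counter $j$ by one;
\item a test $Z_j$, which can be passed only when counter $j$ is zero;
\item an output letter $\mathsf a$, $\mathsf b$ or $\mathsf c$, or the empty
letter.
\end{itemize}
A \emph{run} is a path from the start to the end that can be traversed when
both counters are initially zero. There is no test for a nonzero counter.

If $\M_j$ halts, let $n_j$ be the sum of $j$ and its running time. Let $w_j$ be
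the concatenation of the words $(\mathsf a^i\mathsf b)^2$ for $1\le i\le n_j$,
$i\ne j$, followed by $\mathsf c$ if $\M_j$ rejects.

\begin{lemma}\label{lem-program}
There is a program whose runs correspond bijectively to the halting machines.
The run belonging to $\M_j$ has the output $w_j$ and can be computed from $j$.
Along every path from the start to the end, the sequence of tests is a power of
$Z_1Z_2Z_1Z_2$, and the last two edges are $Z_1,Z_2$.
\end{lemma}

\begin{proof}
The map $j\mapsto w_j$ is partial computable. So there is a deterministic
register machine which, on input $j$, halts exactly when $\M_j$ does, and which
then has emitted $w_j$ letter by letter. Following \cite[Chapter 14]{Minsky},
encode its registers as the exponents of the first primes in a single integer
$n\ge1$, initially $2^j$. An instruction then either multiplies $n$ by a prime
$p$, or branches on whether $p$ divides $n$ and divides if it does.

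Each instruction is a finite union of transitions of the form
$$
n=pk+i\ \longmapsto\ p'k+i'\qquad(k\ge0),
$$
exactly one of which applies to a given $n$. Multiplication is $k\mapsto pk$.
Conditional division consists of $pk\mapsto k$ and of $pk+i\mapsto pk+i$ for
$0<i<p$. Add an initial state with two transitions $k\mapsto2k$. One returns to
that state, and the other starts the machine. Beginning with $n=1$, this
produces every input $2^j$, $j\ge1$, in exactly one way.

The states become vertices of the program. For each transition, join its two
states by a new subgraph. It begins with an edge carrying the emitted letter,
possibly empty, and continues from left to right with
$$
D_1^{\,i}\,(D_1^{\,p}I_2)^*\,Z_1\,(D_2I_1^{\,p'})^*\,Z_2\,I_1^{\,i'}\,
(D_1I_2)^*\,Z_1\,(D_2I_1)^*\,Z_2 .
$$
A star denotes a loop attached at the current vertex. Suppose that we enter
with the counters $(n,0)$. Each test then determines the number of turns of the
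preceding loop. So the subgraph can be traversed only if $n=pk+i$ with $k\ge0$,
and then in exactly one way. We leave it with the counters $(p'k+i',0)$.

Finally, join a new start vertex to the initial state by $I_1$. Join the
halting state to a new end vertex by an empty edge followed by
$D_1^*Z_1Z_2Z_1Z_2$.
\end{proof}

Fix this program and a sign $\varsigma\in\{1,-1\}$. To each label we assign a
matrix of polynomials acting on $\C^2\otimes\C^2\otimes\C^2$. Let
$e=(1,0)^T$. The labels $I_j$, $D_j$, $Z_j$ act on the $j$-th factor by
$$
\begin{pmatrix}2d_j&-u_j\\u_j&0\end{pmatrix}^3,\qquad
\begin{pmatrix}0&u_j\\-u_j&2d_j\end{pmatrix}^3,\qquad T_j\,ee^T,
$$
respectively. The letters $\mathsf a$, $\mathsf b$, $\mathsf c$ act on the
third factor by
$$
\begin{pmatrix}1&0\\q&1\end{pmatrix},\qquad
\begin{pmatrix}-1&1\\0&0\end{pmatrix},\qquad
\begin{pmatrix}\varsigma&0\\0&\varsigma\end{pmatrix},
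$$
and the empty letter acts by the identity.

Let $\mathbf T$ be the block matrix indexed by the vertices whose $(v',v)$
entry is the sum of the matrices of the edges from $v$ to $v'$. Let $\mathbf i$
and $\mathbf o$ be the vector $e\otimes e\otimes e$, placed at the start and at
the end vertex respectively. For rational $\eps>0$ put
$$
R=1-\eps\mathbf T,\qquad M=\eps\,\mathbf o^TR^{-1}\mathbf i .
$$
For polynomials $G$ and $G'$, the operator $1+G+G'M$ is the Schur complement of
$R$ in the polynomial matrix
\begin{equation}\label{schur}
\begin{pmatrix}1+G&G'\mathbf o^T\\-\eps\mathbf i&R\end{pmatrix}.
\end{equation}

\begin{proposition}\label{prop-M}
Let $\mathcal S$ be a closed vertical strip in $0<\re z<5$ containing the line
$\re z=5/2$, and let $\eps$ be sufficiently small. For $q\in[0,1]$, the
operator $R$ is invertible in \textup{(R1)--(R3)}. On the orthant, $M$ has the
symbol
$$
m(z;q)=\sum_{\M_j\text{ halts}}c_j(z)\,\omega_j(q),\qquad
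\omega_j(q)=\varsigma_j\prod_{1\le i\le n_j,\ i\ne j}(iq-1)^2 .
$$
Here $\varsigma_j=1$ if $\M_j$ accepts, and $\varsigma_j=\varsigma$ if it
rejects. Each $c_j$ is a power of $\eps$ times a product of functions
$b_{\mu\mu'}$, and this expression can be computed from $j$. The suprema of the
moduli of the terms, over $z\in\mathcal S$ and complex $|q|\le2$, have sum at
most $1/4$. Moreover,
\begin{equation}\label{interp}
m(z;1/l)=m_l(z)+\begin{cases}c_l(z)\,\omega_l(1/l)&\text{if $\M_l$ halts},\\
0&\text{otherwise},\end{cases}
\end{equation}
where $m_l(z)=\sum_{n_j<l}c_j(z)\omega_j(1/l)$ is a finite sum that can be
computed from $l$. If $\M_l$ halts, then $\omega_l(1/l)$ is nonzero and has the
sign $\varsigma_l$.
\end{proposition}

\begin{proof}
The $X_{jk}$ are contractions, so the matrices of the edges are bounded
uniformly in (R1)--(R3). For small $\eps$ the Neumann series for $R^{-1}$
converges. It expresses $M$ as a sum over the paths from the start to the end,
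in which a path of length $L$ has the weight $\eps^{L+1}$.

On the orthant, the matrices of $I_j$ and $D_j$ are
$u_j^3S(\theta_j)^{3}$ and $u_j^3S(\theta_j)^{-3}$, where
$$
S(\theta)=\begin{pmatrix}2\cos\theta&-1\\1&0\end{pmatrix}.
$$
For $n\in\Z$ put $\psi_n=\bigl(\sin(3n+1)\theta,\ \sin3n\theta\bigr)^T$. The
addition formula gives $S^{\pm3}\psi_n=\psi_{n\pm1}$. Since $3n+1=\pm1$ only
for $n=0$, we also have
$$
\mathsf p\,ee^T\psi_0=\psi_0,\qquad \mathsf p\,ee^T\psi_n=0\quad(n\ne0).
$$
Represent the counter values $(n,n')$ by the functions
$$
\phi(r_1,r_2)\,\psi_n(\theta_1)\otimes\psi_{n'}(\theta_2)\otimes\mathbf v,
\qquad\mathbf v\in\C^2 .
$$
By \eqref{polar}, each edge acts on $(n,n')$ exactly as its label prescribes,
and a failed test gives zero. On the radial factor, $I_j$ and $D_j$ act by
$u_j^3$, and a passed test $Z_j$ acts by $t_j$.

The function $Wg\otimes e\otimes e\otimes e$ represents $(0,0)$. Hence only
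runs contribute to $MW$. Along a run the tests alternate, beginning with $Z_1$
and ending with $Z_2$. By \eqref{radial}, the radial factor $\phi_1$ is
multiplied by one function $b_{\mu\mu'}(z)$ for each test. The counters end at
$(0,0)$. On the third factor, the word $\mathsf a^i\mathsf b$ sends $e$ to
$(iq-1)e$, so $w_j$ contributes $\omega_j(q)$. This proves the formula for $m$.

The number of paths of length $L$ grows at most exponentially in $L$. The
functions $b_{\mu\mu'}$ are uniformly bounded on $\mathcal S$, and the matrices
of the letters have norm at most $3$ for $|q|\le2$. This gives the bound $1/4$
for small $\eps$.

Finally, $\omega_j(1/l)\ne0$ exactly when $j=l$ or $n_j<l$. These two cases
exclude each other, since $n_j\ge j$. The indices with $n_j<l$ are found by
running each of the first $l$ machines for $l$ steps. This proves
\eqref{interp} and the remaining assertions.
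\end{proof}

\subsection{Fredholm theory in the cube}\label{subsec-cube}

We use the following case of the theorem of Gohberg and Krein; see
\cite[Chapter 9]{BS}. Let $f$ be continuous for $s\in\R$, with
$f(\pm\infty)=1$, and let $\chi$ be the characteristic function of $r>1$. Then
the Wiener--Hopf operator $\chi\op(f)\chi$ on $L^2((1,\infty),dr/r)$ is
semi-Fredholm if and only if $f$ has no zero. In that case it is Fredholm, and
its index is the winding number of $f$ for increasing $s$. To fix the sign,
note that with $t=\log r$ the operator $(\partial_t-1)(\partial_t+1)^{-1}$ has
index $-1$. Its symbol $(s+i)/(s-i)$ has winding number $-1$.

\begin{proposition}\label{prop-cube}
Let $F=1+G+G'M$, where $G$ and $G'$ are polynomials in $a_1,\dots,a_4,T_1,T_2$.
Assume that each of their monomials has the left factor $K$, and contains each
of $T_1$ and $T_2$ an even number of times. Assume also that on the orthant $F$
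has a continuous symbol $f$ with $f(\pm\infty)=1$.

Then $F$ is semi-Fredholm on $H^1_0(Q)$ if and only if $f$ has no zero on the
line $\re z=5/2$. In that case $F$ is Fredholm, and its index is $16$ times the
winding number of $f$.
\end{proposition}

\begin{proof}
We write $\equiv$ for equality modulo compact operators.

\emph{Step 1: comparison of the cube with the orthant.} Divide $\Gamma$ into
the boxes $\prod_j(2n_j-2,2n_j]$. For a parity $\sigma\in(\Z/2)^4$, let
$[\xi]_\sigma$ be the point of $\N^4$ of parity $\sigma$ in the box containing
$\xi$. Define an isometry
$$
E:\ell^2(\N^4)\to L^2(\Gamma)\otimes\C^{16},\qquad
(E\phi)_\sigma(\xi)=\tfrac14\,\phi([\xi]_\sigma).
$$
The projection $\Pi=EE^*$ averages over the boxes. Let $J_1$ and $J_2$ be the
commuting involutions of $\C^{16}$ that add $(1,1,0,0)$ and $(0,0,1,1)$ to
$\sigma$. Let $\hat a_j$ and $\hat T_j$ be the orthant realizations of $a_j$
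and $T_j$, tensored with $1$ and $J_j$ respectively. We claim that
\begin{equation}\label{intertwine}
EY\equiv\hat YE\qquad\text{for }Y=a_1,\dots,a_4,T_1,T_2,
\end{equation}
where $Y$ is realized on the cube.

For $Y=a_j$, the difference maps the standard basis of $\ell^2(\N^4)$ to
mutually orthogonal vectors whose norms tend to zero. So it is compact.

For $Y=T_1$, Lemma \ref{lem-traces} gives $ET_1=\tilde T_1E$, where
$$
(\tilde T_1\phi)_\sigma(\xi)=\frac4{\pi^2}\,v_1([\xi]_\sigma)
\int v_1([\eta]_{\sigma'})\,\phi_{\sigma'}(\eta)\,d\eta_1d\eta_2
$$
with $\sigma'=\sigma+(1,1,0,0)$ and $\eta=(\eta_1,\eta_2,\xi_3,\xi_4)$. For
fixed $(\xi_3,\xi_4)$ we have
$$
v_1=r_2^{-1}V(\xi_1/r_2,\xi_2/r_2),\qquad
V(\zeta)=\zeta_1\zeta_2(1+|\zeta|^2)^{-5/2}.
$$
Thus the norm of $v_1$ in $L^2(d\xi_1d\xi_2)$ is constant. By dominated
convergence, its distance from $v_1([\,\cdot\,]_\sigma)$ in this norm tends to
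zero as $r_2\to\infty$. Hence
$\|1_{r_2>L}(\tilde T_1-\hat T_1)\|\to0$ as $L\to\infty$.

The operator $1_{r_2\le L}ET_1$ has finite rank. The operator
$1_{r_2\le L}\hat T_1E$ is Hilbert--Schmidt. To see this, apply Bessel's
inequality for each fixed $(\xi_3,\xi_4)$, and integrate over the bounded set
$r_2\le L$. This proves \eqref{intertwine} for $T_1$, and $T_2$ is treated in
the same way.

The operators in \eqref{intertwine} are self-adjoint, so
$\hat Y\Pi\equiv EYE^*\equiv\Pi\hat Y$. Both this relation and
\eqref{intertwine} pass to polynomials and to $R^{-1}$. Hence
$$
F\equiv E^*\hat FE,\qquad \hat F\Pi\equiv\Pi\hat F .
$$
By the hypothesis and Lemma \ref{lem-program}, every word in the expansion of
$F$ contains each $T_j$ an even number of times. So $\hat F$ is the orthant
realization of $F$, tensored with the identity of $\C^{16}$. From now on $W$ is
tensored with this identity too.

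\emph{Step 2: averaging over boxes acts as a cut-off.} We claim that
\begin{equation}\label{cutoff}
\Pi W\op(g)\equiv W\chi\op(g)
\end{equation}
for every continuous function $g$ of $s$ that vanishes at infinity. By
approximation we may assume $g\in C_0^\infty(\R)$. Let $\chi_L(r)=\chi_0(r/L)$,
where $\chi_0$ is smooth, vanishes for $r\le1$, and equals $1$ for $r\ge2$. The
difference of the two sides of \eqref{cutoff} is
$$
\Pi W(1-\chi_L)\op(g)+W(\chi_L-\chi)\op(g)-(1-\Pi)W\chi_L\op(g).
$$
The first term is compact. Indeed, on the orthant $T_2W$ is a positive multiple
of $W$, and $E^*\hat T_21_{r_1\le2L}$ is Hilbert--Schmidt by Step 1. The second
term is Hilbert--Schmidt, because $\chi_L-\chi$ has compact support in
$(0,\infty)$.

For the third term, use Poincar\'e's inequality on the boxes, which gives
$\|(1-\Pi)\phi\|\le C\|\nabla\phi\|$. The function $w$ is homogeneous of degree
$-2$, and $|w|+|\nabla w|\le C(1+r_2)^{-3}$ for $r_1=1$. Consequently
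$$
\|\nabla W\psi\|^2\le C\int_0^\infty r^{-2}\bigl(|\psi|^2+|r\psi'|^2\bigr)
\frac{dr}r .
$$
Since $r\partial_r\op(g)$ is bounded, the third term has norm $O(1/L)$. Letting
$L\to\infty$ proves \eqref{cutoff}.

\emph{Step 3: reduction to a Wiener--Hopf operator.} Write $\hat F=1+\hat Y$
and $g=f-1$. Because of the left factor $K$, we have $\hat Y=WW^*\hat Y$. Thus
$$
F\equiv1+(E^*W)(W^*\hat YE).
$$
For bounded operators $B$ and $C$, the operators $(1+BC)\oplus1$ and
$1\oplus(1+CB)$ differ by invertible factors. As regards the semi-Fredholm
property and the index, we may therefore replace $F$ by
$$
1+W^*\hat Y\Pi W\equiv1+W^*\Pi\hat YW=1+W^*\Pi W\op(g)\equiv1+\chi\op(g).
$$
The last operator is triangular with respect to the projections $\chi$ and
$1-\chi$. Its diagonal entries are the identity and sixteen copies of
$\chi\op(f)\chi$. The theorem of Gohberg and Krein completes the proof.
\end{proof}

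\end{document}
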